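\documentclass[a4paper,11pt,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\D}{{\rm div}\,}
\newcommand{\ha}{\widehat{\alpha}}
\newcommand{\hb}{\widehat{b}}
\newcommand{\dds}{\frac{\rm d}{{\rm d}s}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{\textsc{Chemotactic Collapse in a 2D Ideal Fluid\\ and its Universal Rate}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study blow-up for the 2D parabolic-elliptic Keller-Segel equation, coupled by gravity to the incompressible Euler equations. The critical mass is $8\pi$. Below it, all solutions are global. For every larger mass, every gravity and every initial velocity, an open set of initial densities collapses in finite time.

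An ideal fluid has no smoothing, so it can only be controlled if one knows how fast the density concentrates. We determine this rate with no symmetry assumption and no closeness to a prepared profile. In particular, when the fluid is absent, every solution with mass between $8\pi$ and $16\pi$ blows up at a single point, at the rate of Herrero and Vel\'azquez. This was known for radial solutions and for specially constructed ones.

We follow the upgrading strategy of Cobb. A few moments of the density are turned into an $L^\infty$ bound, which the subcritical gravity coupling turns into a bound on the flow.
\end{abstract}

{\footnotesize \textbf{Key words:} Chemotaxis, Euler Equations, Critical Mass, Type II Blow-up, Moment Method

\textbf{2020 Mathematics Subject Classification:} 35B44 (main), 35Q92, 35Q31, 35K58}

\section{Introduction}

This article deals with the formation of singularities in the following Euler-Keller-Segel system, set on the plane $\R^2$:
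\begin{equation}\label{EKS}
\begin{cases}
\partial_t u + (u\cdot\nabla)u + \nabla\Pi = ng\\
\partial_t n + u\cdot\nabla n = \Delta n - \D(n\nabla c)\\
-\Delta c = n\\
\D(u)=0.
\end{cases}
\end{equation}
The density $n\geq0$ describes cells which diffuse and climb the gradient $\nabla c=-\frac1{2\pi}\frac{x}{|x|^2}*n$ of a signal they emit. They are carried by an ideal fluid of velocity $u$, pressure $\Pi$ and vorticity $\omega$, and they act on it through their weight. The gravity $g\in\R^2$ is a constant vector. When $g=0$ and $u=0$, we are left with the Keller-Segel equation
\begin{equation}\label{KS}
\partial_t n=\Delta n-\D(n\nabla c),\qquad -\Delta c=n.
\end{equation}

We first review what is known on these two problems and discuss their scaling. We then state Theorem \ref{t:main} and outline its proof.

\subsubsection*{AI Statement}

This article was written by an AI system.

\subsection{Context on Chemotactic Collapse}

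\subsubsection{Keller-Segel Equations}

A solution of \eqref{KS} blows up in finite time exactly when its mass exceeds $8\pi$ \cite{Wei}. At the blow-up time $T$, the density converges to a measure with finitely many atoms \cite{SS}, whose masses are multiples of $8\pi$ \cite{Suzuki}.

The speed of the collapse is much harder to find. Herrero and Vel\'azquez \cite{HV,Vel} exhibited radial solutions which concentrate a mass $8\pi$ and satisfy
\begin{equation}\label{rate}
\|n(t)\|_{L^\infty}=\frac1{T-t}\exp\Big((1+o(1))\sqrt{2|\log(T-t)|}\Big).
\end{equation}
Rapha\"el and Schweyer \cite{RS} proved that this regime is stable among radial solutions. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} refined the asymptotics and allowed small non-radial perturbations. Solutions with several such blow-up points are built in \cite{BDDM}. Mizoguchi \cite{Miz} showed that \eqref{rate} governs all radial blow-up, and Buseghin and Collot \cite{BC} recently classified the radial dynamics.

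Outside of radial symmetry, these results concern solutions that start close to a prepared profile. To our knowledge, it has remained open whether \eqref{rate} holds for a general collapse. Some restriction on the mass is natural here, because two solitons may collide and form an atom of mass $16\pi$ \cite{CGMN2}.

\subsubsection{Fluid Couplings}

When $g\neq0$, the fluid cannot stay at rest around an aggregate and radial symmetry is lost. The flow may even remove the singularity. Hu, Kiselev and Yao \cite{HKY} proved that arbitrarily weak buoyancy does so under Darcy's law; see also \cite{HK} for strong buoyancy in a Stokes flow.

For viscous fluids in 2D, the mass threshold for global existence is studied by Wang, Wei and Zhang \cite{WWZ} and by Du, Wang and Zhang \cite{DWZ}. In 3D, Li and Zhou \cite{LZ} constructed blow-up in a Navier-Stokes flow by perturbing an explicit self-similar solution and using the subcriticality of the coupling. The collapse \eqref{rate} is not self-similar, and we know of no blow-up result for \eqref{EKS} with $g\neq0$.

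Our starting point is the work of Cobb \cite{Cobb} on an Euler-chemotaxis system with cubic damping. He proves global well-posedness without any free energy. Because the gravity term is subcritical, weak bounds on the density give stronger bounds on the flow, and he repeats this upgrade until the vorticity is bounded.

\subsection{Scaling Considerations and Regularity Upgrading}

If $(n,u)$ solves \eqref{EKS} with gravity $g$, then
\begin{equation}\label{scaling}
n_\lambda(t,x)=\lambda^2n(\lambda^2t,\lambda x),\qquad u_\lambda(t,x)=\lambda u(\lambda^2t,\lambda x)
\end{equation}
solves it with gravity $\lambda g$. So gravity is subcritical by a full power of the length scale.

This is not enough by itself. The vorticity accumulates $\nabla n$ in time and nothing dissipates it. A very thin aggregate that lasted long enough would create a flow capable of disrupting the collapse, and the usual virial argument does not exclude this. However, suppose we know that $\|n\|_{L^\infty}\lesssim(T-t)^{-1-\varepsilon}$. Then the chain of upgrades of \cite{Cobb},
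\begin{equation*}
\|n\|_{L^\infty}\ \longrightarrow\ \|u\|_{L^2}\text{ and }\|\nabla n\|_{L^\infty}\ \longrightarrow\ \|\omega\|_{L^\infty}\ \longrightarrow\ \|u\|_{L^\infty},
\end{equation*}
gives $\|u\|_{L^\infty}\lesssim(T-t)^{-1/4-\varepsilon}$, far below the critical size $(T-t)^{-1/2}$. What we need is therefore a proof of the blow-up rate that tolerates a rough, non-radial drift.

\subsection{Main Result}

We consider initial data $0\leq n_0\in L^1\cap H^3$, with $n_0\neq0$, and divergence-free $u_0\in H^3$. They give rise to a unique maximal solution, which is global unless $\|n\|_{L^\infty}$ blows up (Proposition \ref{p:LWP}).

\begin{thm}\label{t:main}
The following points hold.
\begin{enumerate}[(i)]
\item If $\int n_0<8\pi$, the solution of \eqref{EKS} is global and $n$ is bounded.

\item Let $n$ be a solution of \eqref{KS} which blows up at time $T<+\infty$, and let $\mu$ be the limit measure of $n(t)$ as $t\to T$. If $0<\mu(\{x_0\})<16\pi$, then $\mu(\{x_0\})=8\pi$ and, for every small enough $r_0>0$,
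\begin{equation}\label{locrate}
\log\Big((T-t)\sup_{B(x_0,r_0)}n(t)\Big)\sim\sqrt{2|\log(T-t)|}\qquad\text{as }t\to T.
\end{equation}
In particular, every solution of \eqref{KS} with $8\pi<\int n_0<16\pi$ blows up in finite time, at a single point, and satisfies \eqref{rate}.

\item Let $\bar n$ be a solution of \eqref{KS} which blows up in finite time. Assume that its limit measure has exactly one atom, of mass less than $16\pi$. For every $M\geq\int\bar n_0$, there is $\varepsilon>0$ such that, if
\begin{equation*}
\|n_0\|_{L^1}\leq M,\qquad\|u_0\|_{L^2}\leq M,\qquad\|n_0-\bar n_0\|_{L^{3/2}\cap L^\infty}+\|\omega_0\|_{L^\infty}+|g|\leq\varepsilon,
\end{equation*}
then the solution of \eqref{EKS} blows up at a finite time $T$. It satisfies \eqref{rate}, its kinetic energy stays bounded, and $n(t)$ converges to a measure with an atom of mass $8\pi$.

\item For every $g$, every $u_0$ and every $m_0>8\pi$, the conclusion of (iii) holds for a non-empty set of initial densities of mass $m_0$, relatively open for the $L^{3/2}\cap L^\infty$ norm.
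\end{enumerate}
\end{thm}

\begin{rmk}
Points (i) and (iv) identify the critical mass of \eqref{EKS}. Point (i) is a classical symmetrization argument, included for completeness. The new results are the rate in (ii), and points (iii) and (iv).
\end{rmk}

\begin{rmk}
For the solutions they treat, \cite{RS,CGMN,Miz,BC} give finer information than \eqref{rate}, such as the profile of the aggregate. We do not recover it. We also do not treat \eqref{EKS} at mass exactly $8\pi$, and we do not claim that all its supercritical solutions blow up.
\end{rmk}

\subsection{Sketch of Proof}

In self-similar variables, the density is close to $8\pi\delta_0$. We never linearize around the soliton, and only follow a few Gaussian moments. One of them, $\alpha$, is unstable and reflects the choice of $T$. Another one, $b$, is neutral, and $V=b-\alpha$ is a localized second moment. The main computation is that, up to small errors,
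\begin{equation*}
\dot\alpha=\alpha+Q,\qquad\dot b=-Q.
\end{equation*}
Here $Q\geq0$ is, up to a constant, the mean squared distance from the center to the line through two cells. A logarithmic test function shows that $Q\approx V/\log(1/V)$ on average. This gives $\log(1/V)\sim\sqrt{2|\log(T-t)|}$. The instability of $\alpha$ then upgrades this weak information to an $L^\infty$ bound.

Several ingredients come from earlier work. The two modes are those of \cite{HV,CGMN}, and heat kernel weights were used for \eqref{KS} in \cite{Wei,BZ}. The dichotomy in Proposition \ref{p:entrance} is of the type introduced by Filippas and Kohn and by Merle and Zaag \cite{FK,MZ}. Proposition \ref{p:tangent} is a case of Suzuki's quantization argument \cite{Suzuki}, and Proposition \ref{p:reg} uses the rescaling method of \cite{PQS}.

\subsubsection*{Summary of the Article}

Section \ref{s:basic} gathers basic estimates, including those on the fluid. Section \ref{s:moments} derives the equations for the moments, and Section \ref{s:trapped} deduces the rate in a trapped regime. Section \ref{s:universal} proves (ii), and Section \ref{s:fluid} proves (iii) and (iv). The appendix contains the local theory and the proof of (i).

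\subsubsection*{Notation and Conventions}

\begin{itemize}
\item $M$ is an upper b\mbox{}ound for the mass. Unless otherwise stated, the constants in $C$, $\lesssim$ and $O(\cdot)$ depend on $M$ only.
\item $\mc D$ is the unit disc, and $z=|y|^2/4$ for $y\in\R^2$.
\item A dot denotes the derivative in the self-similar time $s=-\log(T-t)$.
\end{itemize}

\section{Basic Estimates}\label{s:basic}

\subsection{Moments and Local Regularity}

For a test function $\phi$, set
\begin{equation*}
\mc K_\phi(x,y)=\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^2},\qquad
\mc B(n,\phi)=\int n\Delta\phi-\frac1{4\pi}\iint\mc K_\phi(x,y)n(x)n(y).
\end{equation*}
Symmetrizing the chemotactic term gives
\begin{equation}\label{weak}
\frac{\rm d}{{\rm d}t}\int n\phi=\mc B(n,\phi)+\int nu\cdot\nabla\phi,
\end{equation}
and therefore
\begin{equation}\label{cont}
\Big|\frac{\rm d}{{\rm d}t}\int n\phi\Big|\lesssim\|\nabla^2\phi\|_{L^\infty}+\|u\|_{L^\infty}\|\nabla\phi\|_{L^\infty}.
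\end{equation}
In particular, $n(t)$ converges to a measure $\mu$ as $t\to T$ whenever $\|u\|_{L^\infty}$ is integrable in time.

\begin{prop}\label{p:virial}
Let $n\geq0$ satisfy \eqref{weak} with $u=0$, and have constant mass $m$. If $m>8\pi$, then $n$ cannot exist for all $t\geq0$. If $0<m<8\pi$, it cannot exist for all $t\leq0$.
\end{prop}

\begin{proof}
For $\phi=1-e^{-|x|^2}$, we have $\Delta\phi=4+O(\phi)$ and $\mc K_\phi=2+O(\phi(x)+\phi(y))$. Hence $I_R=\int n\,\phi(x/R)$ satisfies
\begin{equation*}
R^2I_R'=4m\Big(1-\frac m{8\pi}\Big)+O(I_R).
\end{equation*}
Since $I_R(0)\to0$ as $R\to+\infty$, for large $R$ the function $I_R$ would become negative, forward in time in the first case and backward in the second.
\end{proof}

\begin{prop}\label{p:reg}
Let $\varepsilon>0$, and let $n$ solve the density equation on $[t_0-r^2,t_0]$ with $r\|u\|_{L^\infty}\leq1$. If $\int_{B(x_0,r)}n(t_0)\leq8\pi-\varepsilon$, then $n(t_0,x_0)\leq C(\varepsilon)r^{-2}$.
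\end{prop}

\begin{proof}
By \eqref{cont}, we may decrease $r$ and $\varepsilon$ by fixed factors and assume that the mass bound holds on all of $[t_0-r^2,t_0]$. Rescale so that $r=1$ and $(t_0,x_0)=(0,0)$.

Suppose that $n_k(0,0)\to+\infty$ for a sequence of such solutions. Let $(t_k,x_k)$ maximize $\min(\sqrt{1+t},1-|x|)^2n_k$ on $[-1,0]\times\overline{\mc D}$, and rescale around this point by the factor $n_k(t_k,x_k)^{-1/2}$. The new densities equal $1$ at the origin. On cylinders which exhaust $]-\infty,0]\times\R^2$, they are bounded by $4$ and have mass at most $8\pi-\varepsilon$. The new velocities tend to zero uniformly, and the $\nabla c_k$ are locally bounded.

By interior parabolic estimates \cite{Lie}, a subsequence converges locally uniformly. The limit satisfies \eqref{weak} with $u=0$ and compactly supported $\phi$, because points at distance more than $R$ contribute at most $M/R$ to $\nabla c_k$. Using wide cut-offs in \eqref{cont}, we see that its mass is constant. This mass lies in $]0,8\pi-\varepsilon]$, which contradicts Proposition \ref{p:virial}.
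\end{proof}

Together with \eqref{cont}, this shows that a solution of \eqref{KS} is bounded near $(T,x)$ unless $\mu(\{x\})\geq8\pi$. It is bounded on the whole plane if there is no such atom.

\subsection{From the Density to the Flow}

The next statement is the form of the upgrading scheme of \cite{Cobb} that we will use.

\begin{prop}\label{p:fluid}
Solutions of \eqref{EKS} satisfy
\begin{gather*}
\|u(t)\|_{L^2}\leq\|u_0\|_{L^2}+|g|\int_0^t\|n\|_{L^2},\qquad
\|\omega(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}+|g|\int_0^t\|\nabla n\|_{L^\infty},\\
\|u\|_{L^\infty}\lesssim\|u\|_{L^2}^{1/2}\|\omega\|_{L^\infty}^{1/2}.
\end{gather*}
Moreover, if $\|n\|_{L^\infty}^{1/2}+\|u\|_{L^\infty}\leq1/r$ on $[t-r^2,t]$, then
$\|\nabla n(t)\|_{L^\infty}\lesssim r^{-1}\sup_{[t-r^2,t]}\|n\|_{L^\infty}$.
\end{prop}

\begin{proof}
The first two bounds are the energy balance and the transport of $\omega$ with source $g\cdot\nabla^\perp n$. For the third, Bernstein's inequalities bound the frequencies of $u$ below $N$ by $CN\|u\|_{L^2}$ and the others by $CN^{-1}\|\omega\|_{L^\infty}$, and we optimize in $N$.

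Finally, $\|\nabla c\|_{L^\infty}\lesssim\|n\|_{L^\infty}^{1/2}$. So the equation $\partial_tn-\Delta n+(u+\nabla c)\cdot\nabla n=n^2$, seen as linear in $n$, has bounded coefficients at scale $r$. The interior $W^{2,1}_p$ estimate gives the last bound.
\end{proof}

\section{Gaussian Moments}\label{s:moments}

\subsection{Frames}

A \emph{frame} at time $t$ is a pair $(T,a)$ with $T>t$ and $a\in\R^2$. We set
\begin{equation*}
\tau=T-t,\qquad\rho(y)=\tau\,n(t,a+\sqrt\tau y),\qquad U=\sqrt\tau\,\|u(t)\|_{L^\infty},
\end{equation*}
and introduce the moments
\begin{gather*}
\alpha=\int\rho e^{-z}-8\pi,\qquad b=\int\rho(1+z)e^{-z}-8\pi,\qquad V=b-\alpha=\int\rho ze^{-z},\\
V_*=\int\rho\,z(1+z)^3e^{-z},\qquad P=\int\rho\,p,\quad\text{where }p(y)=\frac{|y|^2}{(1+|y|^2)^{3/2}}.
\end{gather*}
Note that $0<V\leq V_*\lesssim P$. With $m=\int_{\mc D}\rho$, we have
\begin{equation}\label{elem}
m=8\pi+\alpha+O(V_*),\qquad\int_{\mc D}\rho|y|\lesssim\sqrt P,\qquad\int_{\R^2\setminus\mc D}\frac\rho{|y|}\lesssim P.
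\end{equation}
The frame is \emph{centered} if $\int\rho\,ye^{-z}=0$. If $T$ is fixed and $a$ depends on time, then \eqref{weak} becomes, with $\beta=\sqrt\tau\,{\rm d}a/{\rm d}t$,
\begin{equation}\label{selfsim}
\dds\int\rho\phi=\mc B(\rho,\phi)+\int\rho\Big(\frac y2-\beta\Big)\cdot\nabla\phi+O\big(U\|\nabla\phi\|_{L^\infty}\big).
\end{equation}

\begin{prop}\label{p:center}
There is $\delta_0>0$ with the following property. If $|\alpha|+P\leq\delta_0$ in a frame $(T,a_0)$, then there is a unique $a\in B(a_0,\sqrt\tau)$ such that $(T,a)$ is centered. It satisfies $|a-a_0|\lesssim\sqrt{\tau P}$, and passing from $a_0$ to $a$ multiplies $|\alpha|+P$ by at most a constant. The center $a$ is a $C^1$ function of $(t,T)$, and along centered frames
\begin{equation}\label{shift}
\tau\partial_T\alpha=V,\qquad\tau|\partial_TV|+\tau|\partial_TP|\lesssim P,\qquad|\beta|\lesssim\sqrt P+U.
\end{equation}
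\end{prop}

\begin{proof}
Centered frames are the critical points of $y_0\mapsto\int\rho\,e^{-|y-y_0|^2/4}$. By \eqref{elem}, this function is within $O(|\alpha|+\sqrt P)$ of $8\pi e^{-|y_0|^2/4}$ in $C^2(\mc D)$. It is therefore strictly concave on $\mc D$, and its gradient at $0$ is $O(\sqrt P)$. The claims on $a$ follow, using the implicit function theorem.

Take $\phi=y_ie^{-z}$, so that $\int\rho\phi=0$ and $\int\rho\nabla\phi=8\pi e_i+O(|\alpha|+P)$. We have $|\mc K_\phi|\lesssim|x|+|y|$ on $\mc D\times\mc D$, and $|\mc K_\phi|\lesssim1/\max(|x|,|y|)$ elsewhere. Hence \eqref{selfsim} and \eqref{elem} give the bound on $\beta$.

Finally, for any $\phi$, we have $\tau\partial_T\int\rho\phi=-\int\rho(\frac y2+\sqrt\tau\partial_Ta)\cdot\nabla\phi$. The choice $\phi=y_ie^{-z}$ gives $\sqrt\tau|\partial_Ta|\lesssim V_*$. The choices $e^{-z}$, $ze^{-z}$ and $p$ give the rest of \eqref{shift}.
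\end{proof}

In the rest of this section, the frames are centered, with $|\alpha|+P$ small and $U\leq1$.

\subsection{Expansion of the Interaction Term}

Let $h(x,y)=|x\wedge y|/|x-y|$ be the distance from the origin to the line through $x$ and $y$. Define
\begin{equation*}
Q=\frac1{16\pi}\iint_{\mc D\times\mc D}h(x,y)^2\rho(x)\rho(y)\geq0,\qquad\mc E=(\sqrt P+|\alpha|)V_*+U.
\end{equation*}

\begin{prop}\label{p:expand}
Let $f\in C^3([0,+\infty[)$ satisfy $|f'|+|f''|\lesssim(1+z)^2e^{-z}$, and $|f'''|\leq B$ on $[0,1]$. Then, with $W=8\pi+\alpha$,
\begin{equation*}
\dds\int\rho f(z)=\int\rho\,(zf''+f'+zf')-\frac W{4\pi}\int\rho f'+\frac{W^2}{8\pi}f'(0)+f''(0)Q+O(\mc E+BPV_*).
\end{equation*}
\end{prop}

\begin{proof}
Set $\phi(y)=f(z)$ and $\psi(y)=f'(z)/2$, so that $\nabla\phi=\psi y$. For $|y|\leq|x|$, we write
\begin{equation}\label{kernel}
\mc K_\phi=\psi(x)+\big(\psi(x)-\psi(y)\big)\frac{y\cdot(x-y)}{|x-y|^2}.
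\end{equation}
The last term is at most $|\psi(x)-\psi(y)|\,|y|/(|x|-|y|)$ in absolute value. We also note that the centering condition implies
\begin{equation}\label{dipole}
\Big|\int_{|y|\leq r}\rho\,y\Big|\lesssim\frac{V_*}r\qquad\text{for }0<r\leq1.
\end{equation}

\step{STEP 1: Pairs with a point outside $\mc D$.} If $1\leq|y|\leq|x|$, then $|\mc K_\phi|\lesssim|y|(1+z)^3e^{-z}/|x|$. These pairs contribute $O(PV_*)$ to $\iint\mc K_\phi\rho\rho$. If $|y|\leq1\leq|x|$, then
\begin{equation*}
\mc K_\phi=\psi(x)+\big(\psi(x)-\psi(0)\big)\frac{x\cdot y}{|x|^2}+O\Big(\frac{|y|^2}{|x|}\Big).
\end{equation*}
By \eqref{elem} and \eqref{dipole}, these pairs and the symmetric ones contribute $2m\int_{\R^2\setminus\mc D}\rho\psi+O(PV_*)$.

\step{STEP 2: Pairs inside $\mc D$.} Write $\psi=\psi(0)+\frac18f''(0)|y|^2+\psi_1$, where $|\psi_1|+|y||\nabla\psi_1|\lesssim B|y|^4$. The kernel \eqref{kernel} is linear in $\psi$. For the quadratic part, we use the identity
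\begin{equation*}
\frac{(|x|^2x-|y|^2y)\cdot(x-y)}{|x-y|^2}=|x|^2+|y|^2+x\cdot y-2h(x,y)^2.
\end{equation*}
For $|y|\leq|x|$, the kernel associated with $\psi_1$ is
\begin{equation*}
\psi_1(x)+\psi_1(y)+\psi_1(x)\frac{x\cdot y}{|x|^2}+O\big(B|x|^2|y|^2\big),
\end{equation*}
as one sees by separating the cases $|y|\leq|x|/2$ and $|y|\geq|x|/2$. The terms containing $x\cdot y$ are estimated with \eqref{dipole}. So these pairs contribute
\begin{equation*}
2m\int_{\mc D}\rho\psi-\psi(0)m^2-4\pi f''(0)Q+O\big((1+B)PV_*\big).
\end{equation*}

\step{STEP 3: Conclusion.} Both $W-m$ and $\int\rho\psi-\psi(0)m$ are $O(V_*)$. We may therefore replace $m$ by $W$ in $2m\int\rho\psi-\psi(0)m^2$, at the cost of $O(V_*^2)$. This gives
\begin{equation*}
\iint\mc K_\phi\rho\rho=W\int\rho f'-\frac12f'(0)W^2-4\pi f''(0)Q+O\big((1+B)PV_*\big).
\end{equation*}
We insert this in \eqref{selfsim}, noting that $\Delta\phi+\frac y2\cdot\nabla\phi=zf''+f'+zf'$. The term in $\beta$ is $O(\mc E)$ by \eqref{shift}, because $\int\rho\nabla\phi=\int\rho\,y(\psi-\psi(0)e^{-z})=O(V_*)$.
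\end{proof}

The choices $f=e^{-z}$ and $f=(1+z)e^{-z}$ give
\begin{equation}\label{ab}
\dot\alpha=\alpha+\frac{\alpha^2}{8\pi}+Q+O(\mc E),\qquad\dot b=-Q+O(\mc E).
\end{equation}
More generally, given a function $\gamma$ with $\gamma(0)=1$, we set $f(z)=-\int_z^\infty\zeta e^{-\zeta}\gamma(\zeta)\,{\rm d}\zeta$ and $J_\gamma=\int\rho f-8\pi f(0)$. Provided $f$ is as in Proposition \ref{p:expand}, we get
\begin{equation}\label{J}
\dot J_\gamma=Q+\int\rho\,z^2e^{-z}\gamma'(z)+O(\mc E+BPV_*).
\end{equation}

\subsection{A Closed System of Inequalities}

We use \eqref{J} to remove $Q$ from \eqref{ab}. For small $\eta>0$, choose a smooth $\gamma$ supported in $[0,\eta]$, with $0\leq\gamma\leq1$, $\gamma(0)=1$ and $|z\gamma'|\leq\eta$. This is possible because $1/z$ is not integrable at $0$. We define
\begin{equation*}
\ha=\alpha-J_\gamma,\qquad\hb=b+J_\gamma.
\end{equation*}

\begin{prop}\label{p:system}
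There is $\delta(\eta)>0$ such that, if $|\alpha|+P\leq\delta(\eta)$, then $\mc E\leq\eta P+U$ and
\begin{align}
|J_\gamma|&\leq C\eta(|\alpha|+V),\label{Jsmall}\\
\Big|\dds\ha-\ha\Big|+\Big|\dds\hb\Big|&\leq C\eta(|\alpha|+V)+C\mc E,\label{hats}\\
\dot P&\leq-\frac14P+C_0(|\alpha|+V+U).\label{P}
\end{align}
The constants $C$ and $C_0\geq1$ do not depend on $\eta$.
\end{prop}

\begin{proof}
We have $|f(0)|\leq\eta$ and $|f(z)-f(0)e^{-z}|\lesssim\eta ze^{-z}$, which gives \eqref{Jsmall}. Estimate \eqref{hats} follows from \eqref{ab} and \eqref{J} once $\delta(\eta)$ is so small that $B\sqrt P\leq1$ and $|\alpha|\leq\eta$.

For \eqref{P}, let $P_1=\int\rho\min(|y|^2,|y|^{-2})$. By \eqref{kernel}, the kernel $\mc K_p$ is
\begin{itemize}
\item $2+O(|x|^2+|y|^2)$ on $\mc D\times\mc D$;
\item $O(|x|^{-3}+|y|/|x|)$ for $|y|\leq1\leq|x|$;
\item $O(|y|^{-3})$ for $1\leq|y|\leq|x|$.
\end{itemize}
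Hence $\mc B(\rho,p)=4m-m^2/2\pi+O(P_1+P^{3/2})=O(|\alpha|+P_1+P^{3/2})$. Next, $\frac y2\cdot\nabla p=-\frac12p+\frac32p/(1+|y|^2)$, and $\int\rho\nabla p=O(P_1)$ by the centering condition. So \eqref{selfsim} gives
\begin{equation*}
\dot P\leq-\frac12P+C\big(|\alpha|+P_1+P^{3/2}+U\big).
\end{equation*}
It remains to note that $P_1\leq C(R)V+CP/R$ for every $R\geq1$, and to take $R$ large.
\end{proof}

\section{The Trapped Regime}\label{s:trapped}

We set $K=100C_0$. We then fix three small constants $\kappa$, $\eta$ and $\delta$, in this order, each small in terms of $M$ and of the previous ones.

\begin{defi}
A centered frame is \emph{trapped} if
\begin{equation*}
0<\hb\leq\delta,\qquad|\ha|\leq\kappa\hb,\qquad P\leq K\hb,\qquad U\leq\hb^{\,2}.
\end{equation*}
\end{defi}

In a trapped frame, \eqref{Jsmall} shows that $|V-\hb|\leq2\kappa\hb$ and $|\alpha|\leq2\kappa\hb$. In particular, $P\lesssim V$ and $\mc E\lesssim V^{3/2}$. Proposition \ref{p:system} then gives three properties.
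\begin{enumerate}[(T1)]
\item $\big|\dds\hb\big|\leq\hb/100$. So $V$ varies by a bounded factor on $s$-intervals of length one.
\item If $P\geq K\hb/2$, then $\dot P\leq-P/8$, and $P/\hb$ has a negative derivative.
\item If $|\ha|=\kappa\hb$, then $|\ha|/\hb$ has a positive derivative.
\end{enumerate}

\subsection{From Moments to $L^\infty$ Bounds}

The disc $|y|\leq C\sqrt V$ carries almost all of the mass $8\pi$, so
\begin{equation}\label{lower}
\sup_{\mc D}\rho\gtrsim1/V.
\end{equation}
The converse is our main upgrade. If the aggregate were much thinner than $\sqrt V$, then an earlier final time $T'$ would also make $\alpha$ small, and \eqref{shift} forbids this.

\begin{prop}\label{p:upper}
Let $0<\sigma\leq1$. Assume that the frame $(T,a)$ is trapped on $[T-2\tau_0,T-\tau_0]$. If $V_0=V(T-\tau_0)$ is small enough in terms of $\sigma$, then $\sup_{\mc D}\rho\leq C(\sigma)V_0^{-1-\sigma}$ at time $T-\tau_0$.
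\end{prop}

We choose $\delta$ so that this applies to all trapped frames when $\sigma=1$.

\begin{proof}
Set $t_0=T-\tau_0$, $t_1=T-2\tau_0$ and $r^2=\tau_0V_0^{1+\sigma}$. By Proposition \ref{p:reg}, it is enough to find $\varepsilon=\varepsilon(\sigma)>0$ such that $\int_{B(x,r)}n(t_0)\leq8\pi-\varepsilon$ for all $x\in B(a(t_0),\sqrt{\tau_0})$. Suppose this fails at some $x$, and set $T'=t_0+r^2/\varepsilon$. We may assume that $V_0\leq\varepsilon^2$, so that $T'-t_0\leq\varepsilon\tau_0$. Primes refer to frames with final time $T'$.

\step{STEP 1: Comparison of frames.} For $t\in[t_1,t_0]$ and $|a'-a|\leq2\sqrt\tau$, we claim that
\begin{equation}\label{compare}
\alpha'\leq CV_0,\qquad P'\lesssim|\alpha'|+V_0.
\end{equation}
The disc $B(a,4\sqrt\tau)$ has mass $8\pi+O(V_0)$. Outside of it, the weights $e^{-z'}$ and $p(y')$ are bounded by $Cp(y)$, so they contribute $O(V_0)$. Inside, we use $0\leq p(y')\lesssim1-e^{-z'}$. The claim follows.

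Moreover, if $|\alpha'|+P'$ is small, the discs of radius $\sqrt\tau/4$ around $a$ and $a'$ each carry a mass close to $8\pi$. They must meet, so that $|a'-a|\leq\sqrt\tau/2$.

\step{STEP 2: Backward evolution.} At time $t_0$, with center $x$, we have $\alpha'\geq-C\varepsilon$. By \eqref{compare}, $|\alpha'|+P'\lesssim\varepsilon$. We center this frame and follow it backward in time, using Proposition \ref{p:system} with a new parameter $\eta'$. As long as $|\alpha'|+P'\leq\delta(\eta')$, Step 1 applies. For $V_0$ small, it gives
\begin{equation*}
\Big|\frac{\rm d}{{\rm d}s'}\ha'-\ha'\Big|\leq C\eta'\big(|\ha'|+V_0\big),\qquad|\alpha'|\lesssim|\ha'|+\eta'V_0.
\end{equation*}
Integrating backward, we obtain
\begin{equation*}
|\alpha'(t)|\leq C\varepsilon\Big(\frac{T'-t_0}{T'-t}\Big)^{1-C\eta'}+C\eta'V_0.
\end{equation*}
If $\varepsilon$ is small in terms of $\eta'$, the condition $|\alpha'|+P'\leq\delta(\eta')$ therefore persists down to $t_1$. If also $C\eta'\leq\sigma/4$, we find
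\begin{equation}\label{back}
|\alpha'(t_1)|\leq CV_0^{1+\sigma/2}+C\eta'V_0.
\end{equation}

\step{STEP 3: Contradiction.} At time $t_1$, we have $\tau'/\tau\in[1/2,3/4]$. Let the final time decrease from $T$ to $T'$. By \eqref{shift}, the centered frames persist and $\alpha$ decreases. By Step 1 and the uniqueness in Proposition \ref{p:center}, they end at the frame of Step 2.

Since $P\lesssim V$, \eqref{shift} also shows that $V$ keeps at least half of its value on an initial interval of length $\tau/C$. Hence $\alpha'(t_1)\leq\alpha(t_1)-V(t_1)/C$. As $\kappa$ is small, this gives $\alpha'(t_1)\leq-V_0/C$. For small $\eta'$ and $V_0$, this contradicts \eqref{back}.
\end{proof}

\subsection{The Rate of Collapse}

We first show that $Q$ controls the part of $V$ which comes from distances of order $\sqrt V$.

\begin{prop}\label{p:nondeg}
Let $\Lambda\geq1$. Assume that the frame has been trapped during one unit of self-similar time, and that $V$ is small in terms of $\Lambda$. Then
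\begin{equation*}
\int\rho\min(z,\Lambda V)e^{-z}\leq\frac V\Lambda+C(\Lambda)Q.
\end{equation*}
\end{prop}

\begin{proof}
Assume that the left-hand side exceeds $V/\Lambda$. We claim that, for some $\theta=\theta(\Lambda)>0$ and $V\leq\theta$, every disc $B(y_0,\theta\sqrt V)$ with $y_0\in\mc D$ has mass at most $8\pi-\theta$.

Suppose not. Then $|y_0|\lesssim\sqrt V$, and the integral of $\rho e^{-z}$ over the complement of the disc is $O(\theta)$. The centering condition and the Cauchy-Schwarz inequality give $|y_0|\lesssim\sqrt{\theta V}$. So the left-hand side is $O(\theta V+\theta\Lambda V)$, which is absurd for small $\theta$.

By Proposition \ref{p:reg}, $\rho\leq C(\Lambda)/V$ on $\mc D$. After rescaling by $\sqrt V$, we have a density bounded by $C(\Lambda)$, with mass at least $7\pi$ in a fixed disc. The Lebesgue measure of the pairs of points of this disc with $h\leq\varepsilon$ tends to zero with $\varepsilon$. Hence $V\leq C(\Lambda)Q$.
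\end{proof}

\begin{prop}\label{p:rate}
If the frame is trapped for all large $s$, then
\begin{equation*}
\log(1/V)\sim\sqrt{2s}\qquad\text{and}\qquad\log\sup_{\mc D}\rho\sim\sqrt{2s}.
\end{equation*}
\end{prop}

\begin{proof}
Fix a large $S$ and a large time $s_1$, and let $V_1=V(s_1)$. Below, $o(1)$ refers to the limit $V_1\to0$ with $S$ fixed, while the constants in $O(\cdot)$ do not depend on $S$.

\step{STEP 1: A logarithmic test function.} Set $\xi=SV_1$ and $\ell=\log(1/\xi)$. We use \eqref{J} with $\gamma(z)=-\log(z+\xi)/\ell$. The corresponding $f$ satisfies the assumptions of Proposition \ref{p:expand}, with $B\lesssim1/(\xi\ell)$. It also satisfies $|f(0)|\lesssim1/\ell$ and $|f(z)-f(0)e^{-z}|\lesssim z(1+z)^2e^{-z}/\ell$. Hence $|J_\gamma|\lesssim V/\ell$ and
\begin{equation}\label{neck}
\dot J_\gamma=Q-\frac{V_\xi}\ell+O\Big(V^{3/2}+\frac{V^2}{\xi\ell}\Big),\qquad\text{where }V_\xi=\int\rho\,\frac{z^2}{z+\xi}e^{-z}\leq V.
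\end{equation}

\step{STEP 2: $V$ is almost constant.} By (T1), $V$ is comparable to $V_1$ on $[s_1,s_1+2S]$, with constants depending on $S$. Integrating \eqref{neck}, we get
\begin{equation*}
\int_{s_1}^{s_1+2S}Q=o(V_1).
\end{equation*}
By \eqref{ab}, $b=b(s_1)+o(V_1)$ on this interval, and so $|\alpha|+V=O(V_1)$ there. Integrating the equation for $\alpha$ backward from $s_1+2S$ gives $\alpha=O(e^{-S}V_1)+o(V_1)$ on $I=[s_1,s_1+S]$. Therefore both $b$ and $V$ equal $V_1(1+O(e^{-S})+o(1))$ on $I$.

\step{STEP 3: Conclusion.} We have $V-V_\xi\leq\int\rho\min(z,\xi)e^{-z}$. Proposition \ref{p:nondeg} with $\Lambda=2S$ and Step 2 give $\int_IV_\xi=SV_1(1+O(1/S)+o(1))$. Adding \eqref{neck} to the equation for $b$ and integrating on $I$, we find
\begin{equation*}
b(s_1+S)-b(s_1)=-\frac{SV_1}\ell\big(1+O(1/S)+o(1)\big).
\end{equation*}
For $L=\log(1/b)$, this reads
\begin{equation*}
L(s_1+S)^2-L(s_1)^2=2S\big(1+O(1/S)+o(1)\big).
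\end{equation*}
We first use this with one large value of $S$. As $\delta$ is small, the right-hand side is at least $S$ for every large $s_1$. With (T1), it follows that $V\to0$. We may then take $S$ arbitrarily large, and obtain $L^2\sim2s$. The second claim follows from \eqref{lower} and Proposition \ref{p:upper}, since $\sigma$ is arbitrary.
\end{proof}

\section{Universality of the Rate}\label{s:universal}

In this section, $n$ solves \eqref{KS}, blows up at time $T$, and $m_*=\mu(\{x_0\})$ lies in $]0,16\pi[$. By Proposition \ref{p:reg}, $m_*\geq8\pi$.

\begin{prop}\label{p:tangent}
We have $m_*=8\pi$. In the frame $(T,x_0)$, $|\alpha|+P\to0$ as $t\to T$.
\end{prop}

\begin{proof}
Let $\tau_k\to0$ and $n_k(t,x)=\tau_kn(T+\tau_kt,x_0+\sqrt{\tau_k}x)$. By \eqref{cont}, a subsequence converges vaguely, locally uniformly in $t\leq0$, to measures $\nu_t$. They have mass $m_*$, and $\nu_0=m_*\delta_0$.

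Call $(t,x)$ regular if $\nu_t(\{x\})<8\pi$. At each time, at most one point is not regular. Near a regular point, Proposition \ref{p:reg} bounds $n_k$ and hence $\nabla c_k$. There, $\nu$ is a continuous non-negative solution of a linear parabolic equation with bounded drift, and it obeys Harnack's inequality \cite{AS}.

Fix $t<0$. If $|x|$ is large, \eqref{cont} shows that the segment $[t,0]\times\{x\}$ is regular. Since $\nu_0$ vanishes near $x$, Harnack's inequality gives $\nu_t(x)=0$. It also shows that the zero set of $\nu_t$ is open in the set of regular points at time $t$, which is connected. Hence $\nu_t=m_*\delta_{x(t)}$ for a continuous curve with $x(0)=0$.

Take a compactly supported $\phi$ equal to $|x-x(-1)|^2$ on a disc containing $x([-2,0])$ in its interior. Passing to the limit in \eqref{weak}, we see that $m_*|x(t)-x(-1)|^2$ is affine on $[-2,0]$, with slope $4m_*-m_*^2/2\pi$. It is non-negative and vanishes at $t=-1$, so it is zero. Thus $m_*=8\pi$ and $\nu_{-1}=8\pi\delta_0$. The weights $p$ and $e^{-z}$ vanish at infinity and the sequence $\tau_k$ was arbitrary, so $|\alpha|+P\to0$.
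\end{proof}

We center these frames with Proposition \ref{p:center}. We still have $|\alpha|+P\to0$, and here $U=0$.

\begin{prop}\label{p:entrance}
For all large $s$, the frame is trapped, with $P\leq K\hb/2$ and $|\ha|\leq\kappa\hb/2$.
\end{prop}

\begin{proof}
Set $X=|\ha|+|\hb|$ and $Z=|\hb|+P/K$. By \eqref{Jsmall}, we have $|\alpha|+V\leq3X$.

\step{STEP 1: The unstable mode is small.} For large $s$, Proposition \ref{p:system} gives
\begin{equation*}
\dds|\ha|\geq|\ha|-C\eta(|\ha|+Z),\qquad\dot Z\leq\frac1{20}(|\ha|+Z).
\end{equation*}
The region $|\ha|\geq\kappa Z/4$ is therefore forward invariant, and $|\ha|$ grows exponentially in it. As $\ha\to0$, we must have $|\ha|\leq\kappa Z/4$ for all large $s$.

\step{STEP 2: Fast decay is impossible.} Suppose that $P>K|\hb|/2$ for all large $s$. Then $X\leq3P/K$, so \eqref{P} gives $\dot P\leq-P/8$. Hence $P+X\leq C'e^{-s/8}$. In this step, $C'$ may depend on the solution.

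By Propositions \ref{p:reg} and \ref{p:tangent}, the density and the drift are bounded in self-similar variables on every annulus around the origin, for large $s$. Since $n>0$, iterating Harnack's inequality along dyadic values of $\tau$ gives $\rho\geq e^{-C's}$ on $\{1\leq|y|\leq2\}$. So $V\geq e^{-C's}$. Splitting the integral $V_*$ where $z$ is a large multiple of $s$, we deduce that $V_*\leq C's^3V$. Therefore $\mc E\leq\eta V$ for large $s$, and \eqref{hats} becomes
\begin{equation*}
\Big|\dds\ha-\ha\Big|+\Big|\dds\hb\Big|\leq C\eta X.
\end{equation*}
Integrating from $+\infty$ gives $X(s)\leq C\eta\int_s^\infty X$. The last integral is positive because $V>0$, so it decays no faster than $e^{-C\eta s}$. This is a contradiction, as $\eta$ is small.

\step{STEP 3: Conclusion.} There are thus arbitrarily large times at which $P\leq K|\hb|/2$. At such a time, $|\ha|\leq\kappa|\hb|/2$ by Step 1, and $V>0$ forces $\hb>0$. The frame is trapped. By (T1), (T2) and Step 1, these inequalities persist.
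\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (ii)]
Proposition \ref{p:rate} gives the rate on $B(a,\sqrt\tau)$. For small $r_0$ and $t$ close to $T$, the disc $B(x_0,2r_0)$ has mass at most $9\pi$, and $B(a,\sqrt\tau/2)$ has mass at least $7\pi$. Proposition \ref{p:reg} then gives $n\lesssim1/\tau$ on $B(x_0,r_0)\setminus B(a,\sqrt\tau)$. This proves \eqref{locrate}.

If $8\pi<\int n_0<16\pi$, the solution blows up by Proposition \ref{p:virial}. Its limit measure has exactly one atom. By \eqref{cont} and Proposition \ref{p:reg}, $n$ is bounded outside every disc around this atom, and \eqref{rate} follows.
\end{proof}

\section{Collapse in the Ideal Fluid}\label{s:fluid}

\begin{proof}[Proof of Theorem \ref{t:main} (iii)]
Let $\bar T$, $\bar\mu$ and $x_0$ be the blow-up time, the limit measure and the atom of $\bar n$. In this proof, $C'$ may depend on $\bar n$ and on the time $t_1$ chosen below, but not on $\varepsilon$.

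\step{STEP 1: Preparation.} The measure $\bar\mu-8\pi\delta_{x_0}$ has no atoms. So we may choose $r_0$ such that $\bar\mu(B(x_0,3r_0))\leq8\pi+\delta/8$, and $\bar\mu(B(x,r_0))\leq7\pi$ whenever $|x-x_0|\geq r_0$. Take $t_1=\bar T-\tau_1$ with $\tau_1$ very small, so that Proposition \ref{p:entrance} holds for $\bar n$ at time $t_1$.

Set $T_\pm=\bar T\pm3\kappa\tau_1$. By \eqref{shift}, moving the final time in $[T_-,T_+]$ changes $V$ and $P$ by $O(\kappa\hb)$. At the endpoints, it changes $\alpha$ by $\pm3\kappa V(1+O(\kappa))$. Hence, at time $t_1$, the centered frames of $\bar n$ satisfy
\begin{equation}\label{init}
0<\hb<\delta\ \text{ and }\ P<K\hb\quad\text{for all }T\in[T_-,T_+],\qquad\pm\ha>\kappa\hb\quad\text{for }T=T_\pm.
\end{equation}

Let $t_2=\bar T-\tau_1/4$ and $Y=L^{3/2}\cap L^\infty$, and note that $\|\nabla c\|_{L^\infty}\lesssim\|n\|_Y$. On $[0,t_2]$, as long as $\|n-\bar n\|_Y+\|u\|_{L^\infty}\leq1$, Proposition \ref{p:fluid} gives $\|u\|_{L^\infty}\leq C'\sqrt\varepsilon$. Duhamel's formula and the singular Gr\"onwall lemma then give $\|n-\bar n\|_Y\leq C'\sqrt\varepsilon$. So, for small $\varepsilon$, the solution exists on $[0,t_2]$ and obeys these two bounds. The weights defining our moments belong to $L^3$, so \eqref{init} also holds for $n$, and $U<\hb^{\,2}$ at time $t_1$.

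\step{STEP 2: Bounds while the frame is trapped.} Fix $T\in[T_-,T_+]$ and assume that the frame is trapped on $[t_1,t_*[$, with $t_*\leq T$. By \eqref{shift}, its center stays within $C\sqrt{\tau_1}$ of $x_0$. Since $\|u\|_{L^\infty}\leq\tau^{-1/2}$ and $\tau_1$ is small, \eqref{cont} gives on this interval
\begin{equation}\label{masses}
\int_{B(x_0,2r_0)}n\leq8\pi+\frac\delta4,\qquad\int_{B(x,r_0/2)}n\leq\frac{15}2\pi\quad\text{if }|x-x_0|\geq r_0.
\end{equation}
The first bound implies that $\hb\leq3\delta/4$. By (T2), $P/\hb$ stays away from $K$. By (T1), $\hb\geq\tau^{1/100}/C'$.

For $t\geq t_2$, we have $T-2\tau\geq t_1$. So Proposition \ref{p:upper} with $\sigma=1$ bounds $n$ on $B(a,\sqrt\tau)$. Elsewhere, \eqref{masses} and Proposition \ref{p:reg} give $n\lesssim1/\tau$. Combining this with Step 1, we obtain
\begin{equation*}
\|n\|_{L^\infty}\leq C'\tau^{-1.02}\qquad\text{on }[0,t_*[.
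\end{equation*}

We now upgrade this bound with Proposition \ref{p:fluid}. First, $\|n\|_{L^2}\leq C'\tau^{-0.51}$ is integrable in time, so $\|u\|_{L^2}\leq C'$. Next, taking $r=\min(\tau^{0.51},\sqrt t)/C'$ gives $\|\nabla n\|_{L^\infty}\leq C'(\tau^{-1.53}+t^{-1/2})$. Therefore
\begin{equation*}
\|\omega\|_{L^\infty}\leq C'\varepsilon\,\tau^{-0.53},\qquad U\leq C'\sqrt\varepsilon\,\tau^{0.235}\leq\frac12\hb^{\,2},
\end{equation*}
provided $\varepsilon$ is small.

It follows that, if $t_*<T$, the solution continues beyond $t_*$. Moreover, the frame can only cease to be trapped through the condition $|\ha|\leq\kappa\hb$.

\step{STEP 3: Choice of $T$.} Let $\mc T_\pm$ be the set of $T\in[T_-,T_+]$ for which the inequality $|\ha|<\kappa\hb$ first fails at a time in $[t_1,T[$, with $\pm\ha>0$ at that time. These two sets are disjoint, and $T_\pm\in\mc T_\pm$ by \eqref{init}. They are relatively open, by (T3), Step 2 and the continuity of the frames in $(t,T)$. Since $[T_-,T_+]$ is connected, some $T$ belongs to neither of them. The corresponding frame is trapped on all of $[t_1,T[$.

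Proposition \ref{p:rate} and the bound $n\lesssim1/\tau$ outside $B(a,\sqrt\tau)$ now give \eqref{rate}. In particular, $T$ is the blow-up time. The kinetic energy is bounded by Step 2.

Finally, \eqref{shift} shows that $a(t)$ converges to a point $a_*$, with $|a(t)-a_*|\lesssim\sqrt\tau$. Let $\chi$ be a cut-off at scale $R\sqrt\tau$ around $a_*$, with $R$ large. By \eqref{cont}, $\int\chi\,n(t)$ and $\int\chi\,{\rm d}\mu$ differ by $O(1/R)$. As $t\to T$, they tend to $8\pi$ and $\mu(\{a_*\})$ respectively. Hence $\mu(\{a_*\})=8\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (iv)]
Let $\bar n_0$ be any admissible density with mass in $]8\pi,\min(m_0,16\pi)[$. By (ii), it satisfies the assumptions of (iii). Let $\varepsilon$ be given by (iii) for $M=\max(m_0,\|u_0\|_{L^2})$. Adding a widely spread bump to $\bar n_0$, we find a density of mass $m_0$ within $\varepsilon/4$ of $\bar n_0$ in $L^{3/2}\cap L^\infty$.

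The scaling \eqref{scaling} preserves the mass and $\|u_0\|_{L^2}$. It multiplies $g$ by $\lambda$ and $\|\omega_0\|_{L^\infty}$ by $\lambda^2$. So, for small $\lambda$, point (iii) applies to every $n_0$ of mass $m_0$ such that $\|\lambda^2n_0(\lambda\,\cdot)-\bar n_0\|_{L^{3/2}\cap L^\infty}<\varepsilon/2$. These densities form a non-empty relatively open set, and the conclusion of (iii) is invariant under scaling.
\end{proof}

\appendix

\section{Appendix: Local Theory and Subcritical Mass}

\begin{prop}\label{p:LWP}
System \eqref{EKS} has a unique maximal solution $(n,u)$ which is continuous on $[0,T_{\max}[$ with values in $(L^1\cap H^3)\times H^3$. For $t>0$, the density is a positive classical solution with constant mass. If $T_{\max}<+\infty$, then $\|n\|_{L^\infty}$ is unbounded.
\end{prop}

\begin{proof}
Set $N=e+\|n\|_{H^3}^2+\|u\|_{H^3}^2$. The usual product and commutator estimates give
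\begin{equation*}
N'+\|\nabla n\|_{H^3}^2\lesssim\big(1+|g|+\|\nabla u\|_{L^\infty}+\|u\|_{L^\infty}^2+\|n\|_{L^\infty}^2\big)N.
\end{equation*}
Existence and uniqueness follow by the standard energy method \cite[Chapter 3]{MB}. The claims on $n$ follow from parabolic regularity and the maximum principle.

Assume that $n$ is bounded on a finite interval. By Proposition \ref{p:fluid}, $\|u\|_{L^2}$ is bounded and $\|\nabla n(t)\|_{L^\infty}\leq C'(1+t^{-1/2}+\sup_{[0,t]}\|\omega\|_{L^\infty}^{1/2})$, with $C'$ depending on the solution. So $\omega$ and $u$ are bounded. The Beale-Kato-Majda inequality \cite{MB} then gives $\|\nabla u\|_{L^\infty}\leq C'\log N$. Hence $N$ stays bounded and the solution continues.
\end{proof}

The last proof is the symmetrization argument of \cite{DNR}, written in terms of level sets. It does not see the flow.

\begin{proof}[Proof of Theorem \ref{t:main} (i)]
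For $k\geq0$, set
\begin{equation*}
\Phi(k,t)=\int(n(t)-k)_+,\qquad\Psi(k)=8\pi\big(1-\sqrt{k/k_0}\big)_+^2.
\end{equation*}
Since $\int n_0<8\pi$, we have $\Phi(\cdot,0)\leq\Psi$ for large $k_0$. A direct computation shows that
\begin{equation}\label{barrier}
4\pi\Psi'/\Psi''+k(\Psi-k\Psi')=0\qquad\text{on }]0,k_0[.
\end{equation}
Fix $t_1<T_{\max}$, $\Lambda>\sup_{[0,t_1]}\|n\|_{L^\infty}$ and $\varepsilon>0$. Suppose that $\Phi$ first touches $\Psi+\varepsilon e^{\Lambda t}$ at a point $(k,t)$ with $t\leq t_1$. Then $t>0$ and $0<k<\Lambda$.

The function $\Phi$ is convex in $k$ and is touched from above, so it is differentiable in $k$ there. Hence $|\{n=k\}|=0$ and $A:=|\{n>k\}|=-\Psi'(k)$. As $\Phi>0$, we have $A>0$, and so $k<k_0$.

Let $\chi_r(j)=(r-|j-k|)_+/r^2$, and test the density equation with $\int_0^n\chi_r$, for small $r$. The transport term vanishes, and we get
\begin{equation*}
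\partial_t\Phi(k,t)=k(\Phi+kA)-\lim_{r\to0}\int\chi_r(n)|\nabla n|^2.
\end{equation*}
The integral $\int\chi_r(n)$ is a second difference quotient of $\Phi$ in $k$, so it is at most $\Psi''(k)+o(1)$. The coarea formula and the isoperimetric inequality give $\int\chi_r(n)|\nabla n|\geq\sqrt{4\pi A}-o(1)$. By the Cauchy-Schwarz inequality, the limit above is at least $4\pi A/\Psi''(k)$.

With \eqref{barrier}, we obtain $\varepsilon\Lambda e^{\Lambda t}\leq\partial_t\Phi\leq k\varepsilon e^{\Lambda t}$, which is absurd. Letting $\varepsilon\to0$, we find $\Phi\leq\Psi$. Thus $n\leq k_0$, and the solution is global by Proposition \ref{p:LWP}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AS} D. G. Aronson, J. Serrin, \emph{Local behavior of solutions of quasilinear parabolic equations}. Arch. Rational Mech. Anal. 25 (1967).

\bibitem{BZ} P. Biler, J. Zienkiewicz, \emph{Blowing up radial solutions in the minimal Keller-Segel model of chemotaxis}. J. Evol. Equ. 19 (2019).

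\bibitem{BC} F. Buseghin, C. Collot, \emph{Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system}. arXiv:2606.20870.

\bibitem{BDDM} F. Buseghin, J. D\'avila, M. del Pino, M. Musso, \emph{Existence of finite time blow-up in Keller-Segel system}. arXiv:2312.01475.

\bibitem{Cobb} D. Cobb, \emph{Critical well-posedness of a Euler-chemotaxis system in 2D}. arXiv:2611.14148.

\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, \emph{Refined description and stability for singular solutions of the 2D Keller-Segel system}. Comm. Pure Appl. Math. 75 (2022).

\bibitem{CGMN2} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, \emph{Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller-Segel system}. arXiv:2409.05363.

\bibitem{DNR} J. I. D\'iaz, T. Nagai, J.-M. Rakotoson, \emph{Symmetrization techniques on unbounded domains: application to a chemotaxis system on $\R^N$}. J. Differential Equations 145 (1998).

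\bibitem{DWZ} L. Du, Y. Wang, Y. Zhang, \emph{On the optimal mass threshold for the two-dimensional Keller-Segel system coupled to the Navier-Stokes equations}. arXiv:2611.09160.

\bibitem{FK} S. Filippas, R. V. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}. Comm. Pure Appl. Math. 45 (1992).

\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, \emph{Singularity patterns in a chemotaxis model}. Math. Ann. 306 (1996).

\bibitem{HK} Z. Hu, A. Kiselev, \emph{Suppression of chemotactic blowup by strong buoyancy in Stokes-Boussinesq flow with cold boundary}. arXiv:2309.04349.

\bibitem{HKY} Z. Hu, A. Kiselev, Y. Yao, \emph{Suppression of chemotactic singularity by buoyancy}. arXiv:2305.01036.

\bibitem{LZ} Z. Li, T. Zhou, \emph{Finite-time blowup for Keller-Segel-Navier-Stokes system in three dimensions}. Comm. Math. Phys. 406 (2025).

\bibitem{Lie} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

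\bibitem{MB} A. Majda, A. Bertozzi, \emph{Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

\bibitem{MZ} F. Merle, H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}. Comm. Pure Appl. Math. 51 (1998).

\bibitem{Miz} N. Mizoguchi, \emph{Refined asymptotics of blowup solutions to a simplified chemotaxis system}. Comm. Pure Appl. Math. 75 (2022).

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner, Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, II: Parabolic equations}. Indiana Univ. Math. J. 56 (2007).

\bibitem{RS} P. Rapha\"el, R. Schweyer, \emph{On the stability of critical chemotactic aggregation}. Math. Ann. 359 (2014).

\bibitem{SS} T. Senba, T. Suzuki, \emph{Chemotactic collapse in a parabolic-elliptic system of mathematical biology}. Adv. Differential Equations 6 (2001).

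\bibitem{Suzuki} T. Suzuki, \emph{Mean Field Theories and Dual Variation}, 2nd edition. Atlantis Press, 2015.

\bibitem{Vel} J. J. L. Vel\'azquez, \emph{Stability of some mechanisms of chemotactic aggregation}. SIAM J. Appl. Math. 62 (2002).

\bibitem{WWZ} W. Wang, D. Wei, Z. Zhang, \emph{Critical mass threshold for the 2D Patlak-Keller-Segel-Navier-Stokes system}. arXiv:2606.02070.

\bibitem{Wei} D. Wei, \emph{Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation}. J. Funct. Anal. 274 (2018).

\end{thebibliography}

\end{document}
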